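# Majority dynamics on $\mathbb Z^2$: exponential fixation and the percolation transition up to time infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Amir and Baldasso proved that majority dynamics on $\mathbb Z^2$ does not percolate at the critical density $p_c(t)$, for each finite time $t$. We extend this to the limiting configuration $t=\infty$, with a polynomial one-arm bound that is uniform in $t\in[0,\infty]$. The main input is exponential fixation at every initial density. We also prove that the transition is sharp for every $t\in[0,\infty]$, that $p_c$ is continuous and strictly decreasing on $[0,\infty]$, and that $p_c(\infty)>1/2$.

## 1. Introduction

Each site of $\mathbb Z^2$ is initially *open* (state 1) with probability $p$ and *closed* (state 0) otherwise, independently. Each site also has an independent rate-one Poisson clock. A site is *unstable* if at most one of its four neighbours has the same state as it. When its clock rings, a site flips if and only if it is unstable.

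Let $\eta_t$ be the configuration at time $t$. Every site flips finitely often [14, 15], so $\eta_\infty=\lim_t\eta_t$ exists. Write $\mathbb P_p$ for the law of the process and $\mathbb P_{p,t}$ for the law of $\eta_t$, and set
$$p_c(t)=\inf\{p:\ \mathbb P_{p,t}[\text{there is an infinite open cluster}]>0\},\qquad t\in[0,\infty].$$
Let $\Lambda_n(x)$ and $S_n(x)$ be the $\ell^\infty$ ball and sphere of radius $n$ about $x$; we omit $x$ when $x=0$. The prefix $*$ means that diagonal steps are allowed.

### Previous results

* Amir and Baldasso [3] proved that for **finite** $t$ there is no percolation at $p_c(t)$. They showed that $p_c$ is continuous and non-increasing on $[0,\infty)$, with $1/2\le p_c(t)<p_c(0)$ for $t>0$. They conjectured exponential fixation for all $p$, the identity $p_c(\infty)=\lim_t p_c(t)$, and strict monotonicity of $p_c$. They left open whether $\eta_\infty$ percolates at criticality.
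* Alves and Baldasso [2] proved, again for finite $t$, a polynomial threshold window and off-critical one-arm bounds of order $\exp(-cn/(\log n)^\varepsilon)$. They also recorded polynomial one-arm decay at $p_c(t)$ for each fixed finite $t$. They conjectured that the off-critical decay is exponential and that $p_c(t)\to1/2$.
* The method of Camia, Newman and Sidoravicius [7] gives stretched-exponential fixation when $\max(p,1-p)>\lim_t p_c(t)$; see [2].
* Baldasso [4] recently gave a general criterion for the absence of critical percolation in planar dependent models. It assumes quantitative decay of correlations, which is the ingredient identified in [3] as missing for $\eta_\infty$.

To my knowledge these are the best previous results on the questions considered here.

### New results

**Theorem 1.** There are absolute constants $C,c>0$ such that, for all $p\in[0,1]$ and $t\ge0$,
$$\mathbb P_p[\eta_u(0)\ne\eta_\infty(0)\text{ for some }u\ge t]\le Ce^{-ct}.$$

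**Theorem 2.**

**(a)** There are absolute constants $C,c>0$ such that, for all $t\in[0,\infty]$ and $n\geq 1$,
$$\mathbb P_{p_c(t),t}[\text{an open path joins }0\text{ to }S_n]\le Cn^{-c}.$$
In particular, $\eta_\infty$ does not percolate at $p_c(\infty)$.

**(b)** Let $t\in[0,\infty]$. If $p<p_c(t)$, the number of sites in the open cluster of the origin has an exponential tail. If $p>p_c(t)$, the same holds for the closed $*$-cluster.

**(c)** The function $p_c$ is continuous and strictly decreasing on $[0,\infty]$. In particular, $p_c(\infty)=\lim_t p_c(t)$.

**(d)** $p_c(\infty)>1/2$.

This proves the three conjectures of [3] listed above and the exponential-decay conjecture of [2]. It disproves the conjecture of [2] that $p_c(t)\to1/2$.

### Tools and credit

Besides planar duality, Russo's formula, the Efron–Stein inequality and Menger's theorem, we use three results.

**(H)** [12] A monotone continuous-time Markov chain on $\{0,1\}^V$, with $V$ finite, whose jumps change one coordinate at a time, preserves positive association.

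**(RSW)** [13, Theorem 1] There is an increasing homeomorphism $\psi$ of $[0,1]$ with the following property. Consider any positively associated bond percolation invariant under the symmetries of $\mathbb Z^2$. Let $h_n$ and $e_n$ be the probabilities of open left-right crossings of $[-4n,4n]\times[-n,n]$ and $[-n,n]\times[-4n,4n]$, respectively. Then $h_n\ge\psi(e_n)$. This applies to site models by opening the edges whose endpoints are both open.

**(BKKKL)** [6], in the form of [10, Section 2]. Let $A$ be an event determined by i.i.d. variables $X_1,\dots,X_n$ with values in any probability space. Put $I_j=\mathbb P[0<\mathbb P(A\mid X_k,\,k\ne j)<1]$. Then $\max_j I_j\ge c\,\mathbb P(A)\mathbb P(A^c)(\log n)/n$, with $c>0$ absolute.

Applying influence inequalities on a torus follows Bollobás and Riordan [5]. Comparing derivatives by local modifications is the method of Aizenman and Grimmett [1], and Grimmett and Li [11] apply it to extra sites placed in faces. The summation over scales in Proposition 12 is in the spirit of [8]. The main new steps are Lemmas 3 and 4, which lead to exponential fixation, and Lemmas 11 and 13, which make local modifications possible despite the unbounded range of dependence.

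## 2. Deterministic facts

The *data* at a site are its initial state and its clock. We assume throughout that all ring times are distinct. For fixed clocks, $\eta_t$ is an increasing function of $\eta_0$.

Given data on a finite set $V$, an *evolution on $V$* assigns a right-continuous step trajectory to each site of $V$ and to each neighbour of $V$. The sites of $V$ follow the rule with the given data, and the other trajectories are arbitrary. The process on $\mathbb Z^2$, or on a large torus, restricts to an evolution on $V$.

A *plaquette* is a set $x+\{0,1\}^2$. A site with two neighbours of its own state cannot flip. By considering the first site to flip, we get the following.

**Persistence.** Monochromatic cycles in $V$, including plaquettes, never change. A monochromatic self-avoiding path in $V$ is unchanged for as long as its endpoints are.

For $W\subset V$, call $x$ *anchored in $W$* at time $u$ if a path in $W$, open at time $u$, joins $x$ to an initially open plaquette contained in $W$. By persistence, an anchored site stays anchored for as long as it stays open. An anchored site always has an open neighbour in $W$.

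**Lemma 3.** Suppose $\Lambda_1(x)\subset V$. If $x$ flips at a ring other than its first, it never flips again. In particular, $x$ flips at most once in each direction.

*Proof.* Call a plaquette a *checkerboard* if each of its four edges joins different states. A flip cannot create a checkerboard, since the flipping site would have had two agreeing neighbours.

Just after its first ring, $x$ has at least two agreeing neighbours. Two edges at $x$ together border at least three of the four plaquettes containing $x$. So from then on, at most one of these plaquettes is a checkerboard.

Just before a later flip, $x$ has three disagreeing neighbours. Thus in two of its plaquettes both neighbours of $x$ disagree with $x$. One of these two is not a checkerboard, so its fourth site also disagrees with $x$. The flip makes this plaquette monochromatic, and it then persists. ∎

A *causal path* is a sequence of rings with increasing times whose consecutive sites are equal or adjacent. Let $K(V,T,R)$ be the event that every causal path in $V\times[0,T]$ has spatial $\ell^\infty$-diameter less than the integer $R$. If this fails, there is such a path with $R+1$ rings and adjacent consecutive sites. Hence
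$$\mathbb P[K(V,T,R)^c]\le |V|\,\frac{4^RT^{R+1}}{(R+1)!}\le|V|e^{-R}\qquad\text{if }R\ge30T.\tag{1}$$

**Tracing disagreements.** Assume $K(V,T,R)$ and $\Lambda_R(y)\subset V$. Suppose two evolutions on $V$ with the same clocks disagree at $y$ at a time $u\le T$. An interval of disagreement at a site starts either at time 0, or at a ring of that site at which a neighbour already disagrees. Going backwards in time, we obtain a walk $y_0,\dots,y_k=y$ and times $0=u_0<\dots<u_k\le u_{k+1}=u$ such that
$$y_j\in\Lambda_R(y),\quad\text{and the evolutions disagree at }y_j\text{ throughout }[u_j,u_{j+1}].\tag{2}$$
The walk stays in $\Lambda_R(y)$ because the rings $(y_j,u_j)$, $j\geq1$, form a causal path. In particular, given the clocks in $V$, the trajectory of $y$ up to time $T$ is determined by the initial states in $\Lambda_R(y)$.

## 3. Exponential fixation

### Large clusters are anchored

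**Lemma 4.** Let $p>0$, $L>R$ and $M=2R+3$. Condition on clocks satisfying $K(\Lambda_{2L},T,R)$. The probability that at time $T$ the origin is joined to $S_L$ by an open path, but is not anchored in $\Lambda_L$, is at most
$$\Big(1+\frac{p^4}{4M^2}\Big)^{-\lfloor (L-R-1)/M\rfloor}.$$

*Proof.* Let $\omega$ be the initial configuration in $\Lambda_{2L}$. Unless stated otherwise, paths and clusters refer to time $T$. Call $y\in\Lambda_{L-R-1}$ *held* if it is anchored in $\Lambda_{R+1}(y)$ at time $T$. Whether $y$ is open, and whether it is held, depend only on $\omega$ in $\Lambda_{2R+1}(y)$.

Suppose $\omega'$ is obtained from $\omega$ by opening a plaquette $Q$. We claim that
$$\text{every }y\in\Lambda_{L-R-1}\text{ whose state at time }T\text{ changes is held for }\omega'.\tag{3}$$
Take the walk in (2). Then $y_0\in Q$, so $Q\subset\Lambda_{R+1}(y)$. By monotonicity, in the process started from $\omega'$ the site $y_j$ is open throughout $[u_j,u_{j+1}]$. If it is anchored in $\Lambda_{R+1}(y)$ at time $u_j$, it remains so until $u_{j+1}$. At that time its open neighbour $y_{j+1}$ is anchored too. Induction proves (3).

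For $r\le L-R-1$, let $F_r$ be the event that the open cluster of $0$ within $\Lambda_r$ meets $S_r$ and contains no held site. These events decrease in $r$, and the event in the lemma is contained in $F_{L-R-1}$.

For $\omega\in F_{r+M}$, choose by a fixed rule a site $v\in S_{r+M}$ of this cluster. Open $Q=v+\{0,1\}^2$ to obtain $\omega'$. Sites at distance at least $M$ from $v$ keep both their state and their held status, so $\omega'\in F_r$. By monotonicity $v$ is still in the cluster, and it is now held. Thus $\omega'\in F_r\setminus F_{r+M}$.

We now bound the weight of the preimages of $\omega'$. Using $\omega'$ alone, choose an open path in $\Lambda_{r+M}$ from $0$ whose last site $y$ is its only held site. Let $\omega$ be any preimage, with associated site $v$. By (3), the sites of the path before $y$ are open for $\omega$. If $\|y-v\|_\infty\ge M$, then $y$ is also open and held for $\omega$, contradicting $\omega\in F_{r+M}$.

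So there are at most $4M^2$ possibilities for $v$. For each, the configurations agreeing with $\omega'$ off $Q$ have total probability $p^{-4}\mathbb P(\omega')$. Therefore
$$\mathbb P(F_{r+M})\le4M^2p^{-4}\big(\mathbb P(F_r)-\mathbb P(F_{r+M})\big).$$
Rearranging and iterating proves the lemma. ∎

We also need a standard Peierls estimate.

**Lemma 5.** There are absolute constants $\varepsilon_0\in(0,1)$ and $C$ with the following property. Tile $\mathbb Z^2$ by the boxes $\Lambda_L(z)$, $z\in(2L+1)\mathbb Z^2$. Suppose each box is *bad* with probability at most $\varepsilon_0$, and that this event depends only on the data in $\Lambda_{5L}(z)$. Then the probability that some $*$-connected set of $k$ boxes contains $\Lambda_L$ and has at least $k-9$ bad boxes is at most $Ce^{-k}$.

*Proof.* There are at most $64^k$ such sets, and each has $2^k$ subsets. Among $k-9$ bad boxes one can select at least $(k-9)/121$ whose sets $\Lambda_{5L}(z)$ are disjoint. The probability is thus at most $128^k\varepsilon_0^{(k-9)/121}$. Choose $\varepsilon_0$ small. ∎

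### The whole trajectory is locally determined

**Proposition 6.** There are absolute constants $C,c>0$ such that, for every $p$, $x$ and $n$, there is an event $D_n(x)$ with the following properties.

* It depends only on the data in $\Lambda_n(x)$, and $\mathbb P_p[D_n(x)^c]\le Ce^{-cn}$.
* On $D_n(x)$, all evolutions on $\Lambda_n(x)$ with these data have the same trajectory at $x$, and $x$ does not flip after time $n/30$.

Theorem 1 follows by taking $n=\lfloor30t\rfloor$.

*Proof.* **Step 1: good boxes.** For large $L$, put $T=L^{1/4}$ and $R=\lceil30T\rceil<L$. Call $\Lambda_L(z)$ *good* if the following hold, and *bad* otherwise.

1. Every site of $\Lambda_{5L}(z)$ rings before time $T$.
2. $K(\Lambda_{5L}(z),T,R)$ holds.
3. At time $T$, every $x\in\Lambda_{2L}(z)$ joined to $S_L(x)$ by an open path is anchored in $\Lambda_L(x)$. The same holds with open and closed exchanged.

Under condition 2, all evolutions on $\Lambda_{5L}(z)$ agree in $\Lambda_{3L}(z)$ at time $T$. So goodness depends only on the data in $\Lambda_{5L}(z)$.

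By (1) and Lemma 4, for each fixed $p$ and large $L$, a box is bad with probability at most $CL^2\exp(-c_pL^{1/4})$. (For $p\in\{0,1\}$, one half of condition 3 is vacuous.) For fixed $L$ this probability is a polynomial in $p$. By compactness of $[0,1]$, we can choose $L=L(p)$ from a finite set so that it is less than $\varepsilon_0$.

**Step 2: chains.** A *chain* is a sequence of flips $(y_1,u_1),\dots,(y_k,u_k)$, all in the same direction, such that $y_{j+1}$ is a neighbour of $y_j$ and $u_{j+1}$ is the first ring of $y_{j+1}$ after $u_j$. All chains below stay away from the boundary of the domain, so their sites are distinct by Lemma 3.

Suppose a site flips at a ring other than its first. It was stable just after its previous ring. So between the two rings, some neighbour flipped in the same direction. Thus a chain can be extended backwards unless it starts at the first ring of a site.

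We claim that, if $\Lambda_L(z)$ is good, no chain starts in $\Lambda_L(z)$ and ends outside $\Lambda_{3L}(z)$. Suppose one does, with flips from open to closed, say. By condition 2, its first flip after time $T$ is at a site $x\in\Lambda_{2L}(z)$. Let $y'$ be the first later site of the chain outside $\Lambda_L(x)$, and let $y$ be its predecessor.

By condition 1 and Lemma 3, each site of the chain from $x$ to $y$ flips only once after time $T$. It is therefore open from time $T$ until its flip in the chain. By condition 3, $x$, and hence $y$, is anchored in $\Lambda_L(x)$ at time $T$. Just before its flip, $y$ is still anchored, so it has an open neighbour in $\Lambda_L(x)$. It also has the open neighbour $y'\notin\Lambda_L(x)$. Hence $y$ cannot flip, a contradiction.

**Step 3: conclusion.** Take $x=0$ and $m=\lfloor n/180\rfloor$. We may assume $n$ is large, taking $D_n(0)=\varnothing$ otherwise. In any evolution on $\Lambda_n$, each flip at $0$ ends a chain which either has $m$ flips, or has fewer and starts at a first ring.

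In the first case, the chain meets at least $k=\lceil m/(2L+1)^2\rceil$ boxes of the tiling. By Step 2, all of them are bad, except possibly the nine with $0\in\Lambda_{3L}(z)$. Let $E_1$ be the event of Lemma 5 for this $k$, restricted to boxes meeting $\Lambda_m$. Then $E_1$ occurs. It depends only on the data in $\Lambda_{m+6L}\subset\Lambda_n$, and $\mathbb P(E_1)\le Ce^{-cn}$.

For the second case, consider a self-avoiding path $y_1,\dots,y_j=0$. Let $u_1$ be the first ring of $y_1$, and let $u_{i+1}$ be the first ring of $y_{i+1}$ after $u_i$. Then $u_j$ is a sum of $j$ independent mean-one exponential variables, so $\mathbb E e^{u_j/2}=2^j$. Let $E_2$ be the event that $u_j>6m$ for some such path with $j\le m$. Then
$$\mathbb P(E_2)\le\sum_{j\le m}4^{j-1}2^je^{-3m}\le(8e^{-3})^m .$$

Outside $E_1\cup E_2$, no evolution has a flip at $0$ after time $6m\le n/30$. On $K(\Lambda_n,n/30,n)$, all evolutions agree at $0$ up to time $n/30$. Set $D_n(0)=K(\Lambda_n,n/30,n)\setminus(E_1\cup E_2)$ and apply (1). ∎

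## 4. Crossing probabilities and proof of Theorem 2(a)

**Lemma 7.** On a finite torus, for each $t\in[0,\infty]$, the law of $\eta_t$ is positively associated. This remains true conditionally on the data outside any fixed set $V$.

*Proof.* The conditional initial law is a product measure. Between rings outside $V$, association is preserved by (H). A ring outside $V$ applies a deterministic increasing map, which also preserves association. For $t=\infty$, pass to the limit. ∎

By Proposition 6, the probability of a local event on the torus $(\mathbb Z/N\mathbb Z)^2$ converges to its $\mathbb P_{p,t}$-probability as $N\to\infty$, uniformly in $(p,t)\in[0,1]\times[0,\infty]$. The torus probabilities are continuous on this compact set. Hence $\mathbb P_{p,t}$ is positively associated, and its local probabilities are jointly continuous in $(p,t)$, including at $t=\infty$.

Define $h_n,e_n$ as in (RSW), and define $h_n^*,e_n^*$ in the same way using closed $*$-paths. By duality, $h_n^*=1-e_n$ and $e_n^*=1-h_n$. Put $\delta=\varepsilon_0/8$. Choose $n_0$ so that $|\Lambda_{3n}|\,\mathbb P_p[D_n(0)^c]\le\varepsilon_0/2$ for all $p$ and all $n\ge n_0$. Define
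$$\mathcal P_-=\{(p,t):e_n<\delta\text{ for some }n\ge n_0\},\qquad \mathcal P_+=\{(p,t):e^*_n<\delta\text{ for some }n\ge n_0\}.$$
Both sets are open in $[0,1]\times[0,\infty]$.

**Lemma 8.** On $\mathcal P_-$, the size of the open cluster of $0$ has an exponential tail. On $\mathcal P_+$, the size of the closed $*$-cluster of $0$ has an exponential tail, and there is almost surely an infinite open cluster.

*Proof.* Suppose $e_n<\delta$ with $n\geq n_0$. Call $\Lambda_n(z)$ good if $D_n(x)$ holds for all $x\in\Lambda_{3n}(z)$ and no open path joins $\Lambda_n(z)$ to $S_{3n}(z)$. This depends only on the data in $\Lambda_{4n}(z)$. It fails with probability at most $\varepsilon_0/2+4e_n\le\varepsilon_0$. All but at most nine of the boxes met by the cluster of $0$ are bad, so Lemma 5 gives the exponential tail.

The same proof applies to closed $*$-clusters on $\mathcal P_+$. In that case, Borel–Cantelli shows that closed $*$-circuits around $0$ cannot be arbitrarily large. By duality there is an infinite open cluster. ∎

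In particular, $\mathcal P_-$ and $\mathcal P_+$ are disjoint. Also $(0,t)\in\mathcal P_-$ and $(1,t)\in\mathcal P_+$. By monotonicity in $p$, there are numbers
$$0<p_-(t)\le p_c(t)\le p_+(t)<1$$
such that $\mathcal P_-=\{p<p_-(t)\}$ and $\mathcal P_+=\{p>p_+(t)\}$.

Put $c_0=\min\{\psi(\delta),\,1-\psi^{-1}(1-\delta)\}>0$. By (RSW) and duality, for all $n\ge n_0$,
$$h_n\ge c_0\ \text{ if }p\ge p_-(t),\qquad\qquad h_n^*\ge c_0\ \text{ if }p\le p_+(t).\tag{4}$$

*Proof of Theorem 2(a).* Take $p=p_c(t)$. By (4) and positive association, the annulus $\Lambda_{4n}\setminus\Lambda_{2n-1}$ contains a closed $*$-circuit around $0$ with probability at least $c_0^4$. Intersect this event with $D_n(x)$ for all $x$ in the annulus. The resulting event depends only on the data in $\Lambda_{5n}\setminus\Lambda_{n-1}$. Its probability is at least $c_0^4/2$ for $n\ge n_1$, where $n_1$ is absolute.

For $n=6^jn_1$, $j\geq0$, these events are independent. Each blocks all open paths across its annulus, which gives the polynomial bound. ∎

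## 5. Sharpness and continuity

Add a vertex, called a *centre*, in the middle of each plaquette, and join it to the four corners. This gives a triangulation. Each centre is open with probability $s$, independently of everything else, and plays no part in the dynamics. From now on, the data at $x$ include the state of the centre $x+(\frac12,\frac12)$, and paths are paths in the triangulation. The word *site* still means a vertex of the original lattice. Lemma 7 remains valid with centres included. For $s=0$ we recover open paths and closed $*$-paths.

Call $(p,t,s)$ *balanced* if, in the plane and for all $n\ge n_0$, the rectangle $[-4n,4n]\times[-n,n]$ has an open left-right crossing with probability at least $c_0$, and a closed one with probability at least $c_0$. By (4), $(p,t,0)$ is balanced whenever $p_-(t)\le p\le p_+(t)$.

We now work on the torus of side $N$, at balanced parameters with $p\in[\kappa,1-\kappa]$ for some $\kappa>0$. Constants may depend on $\kappa$, but not otherwise on $(p,t,s)$.

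Let $A$ be the event that the configuration at time $t$ has a non-contractible open cycle. Let $\mathrm{Piv}$ be the event that changing the *initial* state of the origin changes whether $A$ occurs, and put $q=\mathbb P(\mathrm{Piv})$. Let $I$ be the influence on $A$ of the data at one site, in the sense of (BKKKL). By translation invariance it is the same for all sites.

**Lemma 9.** We have $I\le4\kappa^{-3}q$. For large $N$, we have $N^2q\ge c\log N$.

*Proof.* Let $Q=\{0,1\}^2$. If $Q$ is initially monochromatic, it stays so. Then neither the clock at $0$ nor the centre of $Q$ affects $A$. By monotonicity, whenever the data at $0$ can affect $A$, making $Q$ initially open gives $A$ and making it initially closed gives $A^c$.

Open the four sites of $Q$ one at a time. One of them is pivotal when the other three have specified initial states, and these states have probability at least $\kappa^3$. This proves $I\le4\kappa^{-3}q$.

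Put $n=\lfloor N/20\rfloor$. By Proposition 6, for large $N$ each $8n\times2n$ rectangle on the torus has a long-way crossing of any prescribed state with probability at least $c_0/2$. A bounded number of open crossings can be glued into a loop around the torus. A bounded number of closed crossings give loops in both coordinate directions, which exclude $A$. By positive association, $\mathbb P(A)\ge c$ and $\mathbb P(A^c)\ge c$. Now apply (BKKKL). ∎

**Proposition 10.** For all $t\in[0,\infty]$ we have $p_-(t)=p_c(t)=p_+(t)$. The function $p_c$ is continuous and non-increasing on $[0,\infty]$.

*Proof.* Suppose $p_-(t)<p_+(t)$, and take $s=0$. Russo's formula, applied conditionally on the clocks, gives
$$\frac{d}{dp}\mathbb P(A)=N^2q\ge c\log N\qquad\text{on }[p_-(t),p_+(t)].$$
This is impossible for large $N$.

Consequently the sets $\{p<p_c(t)\}$ and $\{p>p_c(t)\}$ are both open, so $p_c$ is continuous.

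Let $t<t'$ and $p>p_c(t)$. By Lemma 8 and duality, with probability tending to one as $k\to\infty$, the configuration $\eta_t$ on $\mathbb Z^2$ has an open circuit in $\Lambda_{2k}$ surrounding $\Lambda_k$. This circuit persists until time $t'$. By Lemma 8, $(p,t')\notin\mathcal P_-$, so $p\ge p_c(t')$. ∎

Lemma 8 and Proposition 10 prove **Theorem 2(b)** and the continuity statement in Theorem 2(c).

## 6. Local modifications

We keep the setting of Section 5. Proposition 6 has the following consequence on the torus.

**Shielding.** If $D_n(x)$ holds for all $x\in S_r$, then changing the data in $\Lambda_{r-n-1}$ does not change the trajectory of any site outside $\Lambda_{r-1}$.

Indeed, the trajectories on $S_r$ are unchanged. Together with the data outside $\Lambda_r$, they determine all trajectories outside $\Lambda_r$.

### Pivotal sites with a well-behaved neighbourhood

Take the configuration at time $t$ and open every vertex in the square $[-r,r]^2$. Let $A_r^+$ be the event that the result has a non-contractible open cycle. Define $A_r^-$ in the same way, closing these vertices instead. Put $\Pi_r=A_r^+\setminus A_r^-$.

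**Lemma 11.** There is a constant $C$ such that $\mathbb P(\Pi_r)\le Cr^2q$ whenever $C\le r\le N/20$.

*Proof.* Let $\mathcal F$ be generated by the data outside $\Lambda_{5r}$, and put $f=\mathbb P(A\mid\mathcal F)$. Let $O$ be the event that an open circuit in $[-4r,4r]^2\setminus(-2r,2r)^2$ surrounds $0$. Let $O'$ be the analogous event for a closed circuit.

In the plane, each of these has probability at least $c_0^4$. On $\bigcap_{x\in\Lambda_{4r}}D_r(x)$, they are decided by the data in $\Lambda_{5r}$, in the same way on the torus as in the plane. So for large $r$, both have conditional probability at least $c_1=c_0^4/2$ given $\mathcal F$.

We have $A_r^+\cap O\subset A$, since a cycle can be rerouted along the circuit without changing its homology class. We also have $(A_r^-)^c\cap O'\subset A^c$, since on $O'$ a non-contractible open cycle cannot visit $[-r,r]^2$. By Lemma 7,
$$f\ge c_1\mathbb P(A_r^+\mid\mathcal F),\qquad1-f\ge c_1\mathbb P\big((A_r^-)^c\mid\mathcal F\big).$$
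Hence
$$c_1\mathbb P(\Pi_r\mid\mathcal F)\le\min(f,1-f)\le2\operatorname{Var}(\mathbf 1_A\mid\mathcal F).$$
By the Efron–Stein inequality, $\mathbb E\operatorname{Var}(\mathbf 1_A\mid\mathcal F)\le|\Lambda_{5r}|\,I$. Lemma 9 completes the proof. ∎

For an integer $m$, put $T=m/30$. Let $G_m$ be the event that

* $D_m(x)$ holds for all $x\in\Lambda_{7m}$;
* $K(\Lambda_{8m},T,m)$ holds;
* there are at most $m^4$ rings in $\Lambda_{8m}\times[0,T]$.

This event depends only on the data in $\Lambda_{8m}$, and $\mathbb P(G_m^c)\le Ce^{-cm}$.

**Proposition 12.** For every sufficiently large $m$, and all $N$ large enough in terms of $m$ and $\kappa$,
$$N^2\,\mathbb P(\mathrm{Piv}\cap G_m)\ge c\log N.$$

*Proof.* Let $B_r=\bigcap_{x\in S_{2r}}D_{r-1}(x)$. This event depends only on the data in $\Lambda_{3r}\setminus\Lambda_r$, and $\mathbb P(B_r^c)\le Ce^{-cr}$. By shielding, $\mathrm{Piv}\cap B_r\subset\Pi_{2r}$, and the event $B_r\cap\Pi_{2r}$ does not depend on the data in $\Lambda_r$.

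Put $r_k=8m\cdot3^k$. Let $E_0=G_m^c$, and let $E_k=B_{r_{k-1}}^c$ for $k\ge1$. Then $E_k$ depends only on the data in $\Lambda_{r_k}$. Let $\ell$ be the largest index with $2r_\ell\le N/20$.

On $\mathrm{Piv}\setminus G_m$, either $B_{r_\ell}$ fails, or there is a least $k\le\ell$ for which $B_{r_k}$ holds. In the second case, $E_k\cap B_{r_k}\cap\Pi_{2r_k}$ occurs. By independence and Lemma 11,
$$\mathbb P(\mathrm{Piv}\setminus G_m)\le\mathbb P(B_{r_\ell}^c)+\sum_{k\le\ell}\mathbb P(E_k)\,\mathbb P(\Pi_{2r_k})\le Ce^{-cN}+Cq\sum_{k\ge0}r_k^2e^{-cr_k}.$$
For large $m$, the last term is at most $q/2$. Now use Lemma 9. ∎

### Rewriting the configuration

**Lemma 13.** Suppose $G_m$ holds. Let $\tau\le T$ and $\zeta\in\{0,1\}^{\Lambda_{3m}}$. One can change initial states in $\Lambda_{4m}$ and delete rings in $\Lambda_{4m}\times[0,\tau]$ so that the configuration at time $\tau$ becomes $\zeta$ on $\Lambda_{3m}$ and is unchanged elsewhere.

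*Proof.* Let $J$ consist of the rings in $\Lambda_{3m+1}\times[0,\tau]$, together with all rings from which a causal path leads to one of them. On $G_m$ we have $J\subset\Lambda_{4m}\times[0,\tau]$.

If a ring outside $J$ precedes a ring in $J$, their sites are neither equal nor adjacent, so their updates commute. We therefore obtain the same configuration at time $\tau$ by first performing the updates in $J$, in order, and then the remaining updates, in order.

Take the result of the updates in $J$ as the new initial configuration, and delete $J$. The configuration at time $\tau$ is unchanged, and now no site of $\Lambda_{3m+1}$ rings by time $\tau$. Replacing the initial states in $\Lambda_{3m}$ by $\zeta$ then affects no other site up to time $\tau$. ∎

A *local modification* of the data may change initial states in $\Lambda_{8m}$ and delete rings in $\Lambda_{8m}\times[0,T]$. If $s\in[1/4,3/4]$, it may also change the centres belonging to the data in $\Lambda_{8m}$.

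**Corollary 14.** Fix a sufficiently large $m$. Suppose every realisation in $\mathrm{Piv}\cap G_m$ has a local modification lying in an event $Z$. Then, for large $N$,
$$N^2\,\mathbb P(Z)\ge c(m,\kappa)\log N.$$

*Proof.* Resample the initial states and centres that may be changed. Delete each ring in $\Lambda_{8m}\times[0,T]$ with probability $1/2$, and add independent Poisson rings of rate $1/2$ there. This operation preserves the law of the data.

Starting from a realisation in $G_m$, it produces any prescribed local modification with probability at least $2^{-m^4}(\kappa e^{-T/2}/4)^{|\Lambda_{8m}|}$. Apply Proposition 12. ∎

In the next two sections, $\sigma^+$ and $\sigma^-$ denote the configurations at time $t$ obtained by making the origin initially open and initially closed. On $\mathrm{Piv}\cap G_m$, shielding by $S_{m+1}$ gives
$$\sigma^+\in A,\qquad\sigma^-\notin A,\qquad\sigma^+\text{ and }\sigma^-\text{ differ only at sites of }\Lambda_m.\tag{5}$$

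## 7. Strict monotonicity: proof of Theorem 2(c)

Suppose $p_c$ is not strictly decreasing. By Proposition 10, it has a constant value $p\in(0,1)$ on some interval $[t_1,t_2]$ with $t_1<t_2<\infty$. Then $(p,t,0)$ is balanced throughout this interval. Fix a large $m$ with $T\ge t_2$. Since $s=0$, open paths are nearest-neighbour paths.

Call a site *active* in a configuration if it is closed, has at least three open neighbours, and opening it takes the configuration from $A^c$ to $A$. An unstable open site lies on no open cycle, so no flip destroys $A$. Therefore
$$\frac d{dt}\mathbb P(A)=N^2\,\mathbb P[0\text{ is active at time }t].\tag{6}$$
Let $Z$ be the event that some site of $\Lambda_{3m}$ is active at time $t$. We verify the hypothesis of Corollary 14.

Take a realisation in $\mathrm{Piv}\cap G_m$, and pass from $\sigma^-$ to $\sigma^+$ one site at a time. By (5), we find a configuration $\sigma\in A$, equal to $\eta_t$ outside $\Lambda_m$, and a site $y\in\Lambda_m$ whose closing destroys $A$.

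Let $\gamma$ be a shortest non-contractible open cycle in $\sigma$. It passes through $y$. It has no chord, since a chord would split it into two shorter cycles, one of them non-contractible. Let $y',y''$ be the neighbours of $y$ on $\gamma$, and let $v$ be another neighbour of $y$. Then $v\notin\gamma$.

Close $y$ and every site of $\Lambda_2(y)\setminus\gamma$. Call the result $\sigma_0$; it is not in $A$. There are two cases.

* **Opening $v$ in $\sigma_0$ does not produce $A$.** Open $v$. Then $y$ is active.
* **Opening $v$ in $\sigma_0$ produces a non-contractible open cycle $\gamma'$.** This cycle passes through $v$. It avoids $y'$ and $y''$, because each of them has only one open neighbour. Starting from $\sigma_0$, close $y',y''$ and open $y$. The site $y$ is isolated, so $A$ still fails. Now $v$ has three open neighbours, namely $y$ and its two neighbours on $\gamma'$. Opening $v$ completes $\gamma'$, so $v$ is active.

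In both cases we obtain a configuration that agrees with $\eta_t$ outside $\Lambda_{3m}$ and has an active site in $\Lambda_{3m}$. Lemma 13, with $\tau=t$, realises it by a local modification.

By (6), translation invariance and Corollary 14,
$$\frac d{dt}\mathbb P(A)\ge\frac{N^2\,\mathbb P(Z)}{|\Lambda_{3m}|}\ge c\log N\qquad\text{for all }t\in[t_1,t_2].$$
This is impossible for large $N$. ∎

## 8. The limiting threshold: proof of Theorem 2(d)

We need two geometric facts.

**Lemma 15.** If a configuration on the triangulated torus has no non-contractible open cycle, then its cycles of closed vertices span the first homology of the torus.

*Proof.* Lift the configuration periodically to the plane. Each open cluster projects injectively to the torus, so open clusters have bounded size. By planar duality, every rectangle whose sides are sufficiently large has a closed long-way crossing. Hence there is an infinite closed cluster, and every box is surrounded by a closed circuit.

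The infinite closed cluster is therefore unique, and so it is invariant under $N\mathbb Z^2$. Paths in it from a vertex to its translates by $(N,0)$ and $(0,N)$ give the two generators. ∎

Let $\Gamma=\{-1,0,1,2\}^2$. It is the disjoint union of four plaquettes, each containing one corner of $\Gamma$.

**Lemma 16.** Let $k\ge20$. Any four distinct sites of $\ell^1$-norm $k$ can be joined to the four corners of $\Gamma$ by disjoint nearest-neighbour paths in $\{\|x\|_1\le k\}$ that meet $\Gamma$ only at their ends.

*Proof.* For $j\ge6$, any four distinct sites of norm $j$ have distinct neighbours of norm $j-1$. To see this in the first quadrant, choose $0<b<j$ such that $(b,j-b)$ is not one of the four sites. Send $(a,j-a)$ to $(a,j-a-1)$ if $a<b$, and to $(a-1,j-a)$ if $a>b$. Do the same in the other quadrants. The maps agree on the axes and are jointly injective. Iterating gives four disjoint paths from the given sites to norm $5$, and these paths avoid $\Gamma$.

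Consider the graph $\{\|x\|_1\le k\}$ with the twelve non-corner sites of $\Gamma$ removed, and delete any three further vertices. The following all survive:

* one of the four paths just constructed;
* one of the circuits $S_6,S_7,S_8,S_9$;
* one of the four horizontal segments running outwards from a corner of $\Gamma$ to $S_9$.

The surviving circuit meets the surviving path and the surviving segment. So three vertices cannot separate the given sites from the corners, and Menger's theorem applies. ∎

*Proof of Theorem 2(d).* Suppose $p_c(\infty)\le1/2$, and take $p=1/2$ and $t=\infty$. By (4), $h_n\ge c_0$ for all $n\ge n_0$. By the symmetry between the two states, closed nearest-neighbour crossings satisfy the same bound. Thus $(1/2,\infty,s)$ is balanced for every $s$. We take $s\in[1/4,3/4]$ and fix a large $m$.

Let $\rho\in\{0,1,2\}$ be the dimension of the subspace of the real first homology spanned by open cycles. It is an increasing function of the configuration, and $A=\{\rho\ge1\}$. Let $\mathcal W$ be the set of centres in $[-7m,7m]^2$. Let $Z$ be the event that changing the state of some single centre in $\mathcal W$ changes $\rho$. Russo's formula and translation invariance give
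$$\frac d{ds}\mathbb E\rho\ge\frac{N^2\,\mathbb P(Z)}{|\mathcal W|}.$$
If $Z$ satisfies the hypothesis of Corollary 14, the right side is at least $c\log N$ on $[1/4,3/4]$, which contradicts $0\le\rho\le2$. It remains to modify an arbitrary realisation in $\mathrm{Piv}\cap G_m$ into $Z$.

**Step 1: two cycles avoiding $\mathcal W$.** Suppose that closing all of $\mathcal W$ takes $\sigma^+$ out of $A$, or that opening all of $\mathcal W$ takes $\sigma^-$ into $A$. Set the initial state of the origin accordingly, and change these centres one at a time. At some stage $Z$ holds, and we are done.

Otherwise, $\sigma^+$ has a non-contractible simple open cycle $\alpha$ avoiding $\mathcal W$. Apply Lemma 15 to $\sigma^-$ with $\mathcal W$ opened. It gives a simple cycle $\beta$, closed in $\sigma^-$ and avoiding $\mathcal W$, whose algebraic intersection number with $\alpha$ is nonzero. The two cycles therefore meet. By (5), they meet only in $\Lambda_m$.

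**Step 2: two excursions with alternating endpoints.** Let $\Delta=\{x\in\mathbb R^2:\|x\|_1\le3m\}$. Both cycles enter the interior of $\Delta$, and near $\Delta$ they use only nearest-neighbour edges. Each excursion of either cycle outside $\Delta$ therefore has two distinct endpoints, which are sites of norm $3m$.

Complete each excursion to a loop using the two straight segments from its endpoints to $0$. The homology class of each cycle is the sum of the classes of its loops. By bilinearity, some loop of $\alpha$ and some loop of $\beta$ have nonzero intersection number. These two loops meet only at $0$, so their endpoints alternate around $\partial\Delta$.

Call the corresponding excursions $\alpha'$ and $\beta'$. By (5), $\alpha'$ is open and $\beta'$ is closed in the actual final configuration.

**Step 3: the modification.** Use Lemma 16 to join the four endpoints to the corners of $\Gamma$. Give each joining path, and the plaquette of $\Gamma$ at its end, the state of the corresponding excursion. Disjoint paths across an annulus preserve cyclic order, so the four plaquettes of $\Gamma$ alternate between open and closed.

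Let $\zeta$ have these prescribed states and agree with $\eta_\infty$ on the rest of $\Lambda_{3m}$. Apply Lemma 13 with $\tau=T$. Let $\alpha''$ and $\beta''$ be the two excursions extended by their joining paths.

We check that $\alpha''$ is open in the modified final configuration. By shielding, sites outside $\Lambda_{6m-1}$ keep their original trajectories, and no centre has been changed. The original process has no flips in $\Lambda_{7m}$ after time $T$. So in the modified process, every site of $\alpha''\cap\Lambda_{6m}$ is open at time $T$, and those on $S_{6m}$ stay open forever.

The two ends of $\alpha''$ lie in open plaquettes, so they also stay open. Every other site of $\alpha''\cap\Lambda_{6m-1}$ has two nearest neighbours in $\alpha''\cap\Lambda_{6m}$, because $\alpha''$ avoids $\mathcal W$. None of these sites can be the first to flip after time $T$. Hence $\alpha''$ is open in the modified final configuration. In the same way, $\beta''$ is closed there.

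**Step 4: a pivotal centre.** Let $w=(\frac12,\frac12)$. Complete $\alpha''$ through the two open plaquettes of $\Gamma$ and through $w$, obtaining a cycle $\hat\alpha$. Complete $\beta''$ through the two closed plaquettes and through $w$, obtaining $\hat\beta$. These cycles meet only at $w$, and they cross there. Their intersection number is $\pm1$.

When $w$ is closed, every open cycle is disjoint from $\hat\beta$, so it has intersection number zero with $\hat\beta$. When $w$ is open, $\hat\alpha$ is an open cycle. Opening $w$ therefore increases $\rho$, and the modified realisation lies in $Z$. ∎

## References

Standard facts on planar duality, gluing of crossings and Russo's formula can be found in [9].

1. M. Aizenman, G. Grimmett. Strict monotonicity for critical points in percolation and ferromagnetic models. *J. Stat. Phys.* 63 (1991), 817–835.
2. C. Alves, R. Baldasso. Sharp threshold for two-dimensional majority dynamics percolation. *Ann. Inst. H. Poincaré Probab. Statist.* 58 (2022), 1869–1886. arXiv:1912.06524.
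3. G. Amir, R. Baldasso. Percolation in majority dynamics. *Electron. J. Probab.* 25 (2020), no. 13. arXiv:1902.03349.
4. R. Baldasso. No infinite clusters at criticality for two-dimensional dependent percolation under abstract hypotheses. arXiv:2607.13308 (2026).
5. B. Bollobás, O. Riordan. A short proof of the Harris–Kesten theorem. *Bull. London Math. Soc.* 38 (2006), 470–484.
6. J. Bourgain, J. Kahn, G. Kalai, Y. Katznelson, N. Linial. The influence of variables in product spaces. *Israel J. Math.* 77 (1992), 55–64.
7. F. Camia, C. M. Newman, V. Sidoravicius. Approach to fixation for zero-temperature stochastic Ising models on the hexagonal lattice. In *In and Out of Equilibrium* (2002), 163–183.
8. H. Duminil-Copin, S. Goswami, P.-F. Rodriguez, F. Severo. Equality of critical parameters for percolation of Gaussian free field level sets. *Duke Math. J.* 172 (2023).
9. G. Grimmett. *Percolation*, 2nd ed. Springer, 1999.
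10. G. Grimmett, S. Janson, J. Norris. Influence in product spaces. *Adv. Appl. Probab.* 48A (2016). arXiv:1207.1780.
11. G. Grimmett, Z. Li. Percolation critical probabilities of matching lattice-pairs. *Random Structures Algorithms* 65 (2024).
12. T. E. Harris. A correlation inequality for Markov processes in partially ordered state spaces. *Ann. Probab.* 5 (1977), 451–454.
13. L. Köhler-Schindler, V. Tassion. Crossing probabilities for planar percolation. *Duke Math. J.* 172 (2023). arXiv:2011.04618.
14. S. Nanda, C. M. Newman, D. L. Stein. Dynamics of Ising spin systems at zero temperature. *Amer. Math. Soc. Transl. Ser. 2* 198 (2000), 183–194.
15. O. Tamuz, R. J. Tessler. Majority dynamics and the retention of information. *Israel J. Math.* 206 (2015), 483–507.
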